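\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\de}{\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\tom}{\tilde{\omega}}
\newcommand{\of}{\omega_{\mathrm{flat},y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[The Chern-Ricci flow and singular fibers]{Gromov-Hausdorff collapsing of the Chern-Ricci flow in the presence of singular fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

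\begin{abstract}
We study the normalized Chern-Ricci flow from an arbitrary Hermitian metric on a compact complex manifold with semiample canonical bundle. In Kodaira dimension one, whatever the dimension and the singular fibers, the flow converges in the Gromov-Hausdorff sense to the base curve. In every other intermediate Kodaira dimension this fails: for certain pluriclosed initial metrics, arbitrarily close to a K\"ahler metric, the limit is not even homeomorphic to the base. We also prove a uniform diameter bound whenever the base is smooth.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\om_0)$ be a compact connected Hermitian manifold of dimension $n$. The normalized Chern-Ricci flow is the equation
\begin{equation}\label{flow}
\frac{\de}{\de t}\om=-\Ric(\om)-\om,\qquad \om|_{t=0}=\om_0,
\end{equation}
where $\Ric(\om)=-\ddb\log\om^n$. It goes back to Gill \cite{G} and Tosatti-Weinkove \cite{TW2}, and it exists for all time precisely when $K_M$ is nef. We write $d_t$ for the distance function of $\om(t)$.

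Tosatti-Weinkove-Yang \cite{TWY} described the flow on an elliptic bundle over a curve of genus at least two, for Gauduchon $\om_0$. They proved exponential $C^0$ convergence to the K\"ahler-Einstein metric of the base, exponential shrinking of the fibers, Gromov-Hausdorff convergence to the base, and $C^1$ convergence of the rescaled fibers. Angella-Tosatti \cite{AT} obtained smooth convergence on the fibers, and on $M$ for special initial metrics. For elliptic surfaces with singular fibers, Gromov-Hausdorff convergence is Conjecture 4.4 of \cite{TW3}. Our aim is to find out how far this picture extends.

From now on $K_M$ is semiample, the Kodaira dimension $m$ satisfies $0<m<n$, and $k=n-m$. We do not assume that $M$ is K\"ahler. The pluricanonical sections define a map $\pi:M\to S$ with connected fibers $M_y$ onto a normal projective variety. The closest results in the literature are the following.
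\begin{itemize}
\item For K\"ahler $\om_0$, Song-Tian \cite{ST} found the limiting metric on $S$. Away from the singular fibers the flow converges to it in $C^0$ \cite{TWY2} and smoothly \cite{HLT}. After earlier work of Song-Tian-Zhang \cite{STZ}, Gromov-Hausdorff convergence to the base was proved for all $m$ by Lee-Tosatti-Zhang \cite{LTZ}.
\item In the non-collapsing case $m=n$, Sun proved Gromov-Hausdorff convergence for Hermitian $\om_0$ when $n=2$ \cite{Su2}, and when $\om_0$ is K\"ahler near the null locus of $K_M$ \cite{Su1}.
\end{itemize}

Suppose that $S$ is smooth, which is automatic if $m=1$. Let $D$ be the set of critical values of $\pi$, and put $S^\circ=S\setminus D$ and $M^\circ=\pi^{-1}(S^\circ)$. For $y\in S^\circ$ let $\of$ be the Chern-Ricci flat metric in $\om_0|_{M_y}+\ddb C^\infty(M_y)$, and let $V(y)=\int_{M_y}\of^k$.

\begin{theorem}\label{main}
Let $m=1$ and let $\om_0$ be any Hermitian metric. There is a K\"ahler metric $\om_S$ on $S^\circ$ with
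\begin{equation}\label{tke}
\Ric(\om_S)=-\om_S+\om_{\mathrm{WP}}+\ddb\log V,
\end{equation}
whose metric completion $(S,d_S)$ is homeomorphic to $S$, such that:
\begin{enumerate}
\item[(i)] $d_t\to\pi^*d_S$ uniformly on $M\times M$. In particular $(M,\om(t))$ converges to $(S,d_S)$ in the Gromov-Hausdorff sense.
\item[(ii)] There are $C,\gamma>0$ such that every fiber, singular or not, has $d_t$-diameter at most $Ce^{-\gamma t}$.
\item[(iii)] Over compact subsets of $S^\circ$, we have $\om(t)\to\pi^*\om_S$ in $C^0$ and $e^t\om(t)|_{M_y}\to\of$ in $C^\infty(M_y)$, uniformly and exponentially fast.
\end{enumerate}
\end{theorem}

Here $\om_{\mathrm{WP}}$ is the Weil-Petersson form. In the setting of \cite{TWY} we have $D=\emptyset$, $\om_{\mathrm{WP}}=0$ and $V$ constant, so Theorem \ref{main} contains the main theorem of that paper. Over a base of higher dimension we still have compactness.

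\begin{theorem}\label{diam}
Let $S$ be smooth, of any dimension, and let $\om_0$ be any Hermitian metric. There are $C,\gamma>0$ such that
$$d_t(x,x')\le C\big(d_0(x,x')^\gamma+e^{-\gamma t}\big)\qquad\text{for all }x,x'\in M,\ t\ge0.$$
In particular the diameter is uniformly bounded. Every sequence $t_i\to\infty$ has a subsequence along which $d_{t_i}\to\pi^*d_\infty$ uniformly, for a continuous pseudo-distance $d_\infty$ on $S$.
\end{theorem}

In view of \cite{LTZ} one expects the limit to be the base for every $m$. This is false, so Theorem \ref{main}(i) covers exactly the range of $m$ in which it can hold.

\begin{theorem}\label{counter}
Let $2\le m<n$. There is a projective $n$-fold $M$ with $K_M$ semiample, Kodaira dimension $m$ and smooth base $S$, with the following property. Arbitrarily $C^\infty$-close to a K\"ahler metric there are Hermitian metrics $\om_0$, with $\de\overline\de\om_0=0$, for which $(M,\om(t))$ converges in the Gromov-Hausdorff sense to a space that is not a topological manifold. For $n=3$, this space is $S$ with six disjoint curves each pinched to a point.
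\end{theorem}

We do not prove a diameter bound when $S$ is singular. For $m\ge2$ we identify the limit only in the examples of Theorem \ref{counter}.

We now outline the proofs. The parabolic Schwarz lemma is not available, so we work with potentials. In Section \ref{secfib} we show that the potential of $\of$ has oscillation at most logarithmic, and gradient at most polynomial, in $1/\mathrm{dist}(y,D)$. In Section \ref{secpot} this yields exponential convergence of the potential of the flow on all of $M$. In Section \ref{secdist} we combine this with a crude bound on the metric to control distances. Section \ref{secflat} contains an improvement of flatness in the style of Savin \cite{Sa}, adapted to collapsing fibers.

The example is in Section \ref{secex}. Near a reducible fiber, a region of fixed size for $\om_0$ can be extremely small for $\of$. Torsion placed in such a region allows one to travel along $D$ almost for free, by spinning quickly in the fiber. The proofs are completed in Section \ref{secproofs}.

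\section{Preliminaries}

Throughout, $S$ is smooth, pullbacks by $\pi$ are suppressed, and $\tau=e^{-t}$. The letters $C,c$ denote positive constants independent of $t$ and of the fiber.

\subsection{The parabolic complex Monge-Amp\`ere equation}
Let $\chi$ be the multiple of the Fubini-Study metric on $S$ for which $\chi=\ddb\log\Omega$ with $\Omega$ a volume form on $M$. Then
\begin{equation}\label{ma}
\om=(1-\tau)\chi+\tau\om_0+\ddb\vp,\qquad \dot\vp+\vp=\log\frac{\om^n}{\tau^k\Omega},\qquad\vp(0)=0.
\end{equation}
Since $\chi^{m+1}=0$, the maximum principle gives $\vp\le C$. The Chern scalar curvature satisfies $\de_tR=\Delta R+|\Ric|^2+R$, so $R\ge-C$ and
$$\de_t(\dot\vp+\vp)=-R-m\le C.$$
As in \cite[Section 6]{TWY}, this converts bounds on potentials into bounds on their time derivatives. Namely, if $\de_t(\dot f+f)\le C$ and $|f|\le\delta$ on $[t-1,t+1]$, then
\begin{equation}\label{dot}
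|\dot f+f|(t)\le C'(\delta+\sqrt\delta).
\end{equation}
To see this, use $\int_t^{t+h}e^{s-t}(\dot f+f)\,ds=O(\delta)$ with $h=\pm\min(1,\sqrt\delta)$.

\subsection{Geometry near the singular fibers}
Using sections of an ample line bundle that cut out $D$, choose a smooth function $L\ge1$ on $S^\circ$ with $\ddb L\le\chi$ which is comparable to $1+|\log\mathrm{dist}(\cdot,D)|$. If $D=\emptyset$, put $L=1$. Call a quantity \emph{moderate} if it is bounded by $e^{CL}$.

By the {\L}ojasiewicz inequality, $|dL|$ and the inverse of the least singular value of $d\pi$ are moderate, and $e^{\ve L}$ is integrable on $M$ for small $\ve$. By the implicit function theorem, every point of a regular fiber $M_y$ is the center of a holomorphic \emph{product chart} $(z,w)$ of radius $e^{-CL(y)}$. Here $z$ is a coordinate on $S$, the changes of coordinates to and from a fixed atlas have moderate derivatives, and $\om_0|_{M_y}$ is uniformly equivalent to the Euclidean metric in $w$. Let $B_r$ denote a Euclidean ball of radius $r$.

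\begin{lemma}\label{cover}
There are finitely many open sets $U_a$, each relatively compact in a chart of $M$, and maps $p_a:U_a\to B_3\subset\mathbb C^k$, affine in that chart, such that every regular fiber $M_y$ has a subfamily with these properties:
\begin{enumerate}
\item[(a)] $p_a:M_y\cap U_a\to B_3$ is a branched covering of degree at most $C$;
\item[(b)] for each $x\in M_y$ there is an $a$ with $x\in p_a^{-1}(B_1)$ such that $dp_a|_{T_xM_y}$ has inverse of norm at most $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Hironaka's flattening theorem \cite{Hi} there is a modification $S'\to S$, biholomorphic over $S^\circ$, such that the closure $M'\subset M\times S'$ of the graph of $\pi|_{M^\circ}$ has $k$-dimensional fibers over $S'$. At a point of such a fiber choose coordinates on $M$ for which all coordinate projections to $\mathbb C^k$ are finite on the fiber. On suitable neighborhoods they are branched coverings of bounded degree on this fiber and all nearby ones. On any $k$-plane, one of them has Jacobian bounded below. We conclude by compactness of the fibers and of $S'$.
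\end{proof}

In particular the regular fibers have bounded $\om_0$-volume. Each is connected and is covered by a moderate number of product charts. Chaining the Euclidean Poincar\'e inequality gives
\begin{equation}\label{poin}
\inf_{s\in\mathbb R}\int_{M_y}|f-s|\,\om_0^k\le e^{CL}\int_{M_y}|df|\,\om_0^k.
\end{equation}
At a point of $M^\circ$ let $\cV=\ker d\pi$. Any complex complement $\cH$ is tangent to a local holomorphic section of $\pi$, and is identified with the tangent space of $S$. For $\om>0$, Fischer's inequality reads
\begin{equation}\label{fischer}
\om^n\le\tbinom nm(\om|_\cH)^m\wedge(\om|_\cV)^k,
\end{equation}
with equality if $\cH$ is $\om$-orthogonal to $\cV$.

\subsection{The equation on the base}
By \cite{TW1}, for $y\in S^\circ$ there are a unique number $G(y)$ and a unique function $\rho_y$ with $\int_{M_y}\rho_y\om_0^k=0$ such that
$$\of=\om_0|_{M_y}+\ddb\rho_y>0,\qquad\tbinom nm e^{G}\of^k\wedge\chi^m=\Omega\quad\text{along }M_y.$$
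By the implicit function theorem they define smooth functions $G$ on $S^\circ$ and $\rho$ on $M^\circ$. Put
$$J=\tbinom nm\om_0^k\wedge\chi^m/\Omega,\qquad\Theta(y)=\max_{M_y}J^{-1}.$$
Evaluating at the extrema of $\rho_y$ gives $c\le e^G\le\Theta\le e^{CL}$. Hence $\of^k/\om_0^k$ is moderate. The next lemma is a quantitative Sard theorem in the spirit of \cite{Yo}.

\begin{lemma}\label{sard}
There are $\ve_0>0$ and $p>1$ with $e^{\ve_0L}\Theta\in L^p(S)$.
\end{lemma}
\begin{proof}
As $\Theta$ is moderate, it suffices to show that $e^{\ve L}\Theta\in L^1$ for some $\ve>0$. We may replace $\om_0$ by a real-analytic metric. By definable choice \cite{DM} there is a subanalytic section $s:S^\circ\to M$ with $J\circ s=\Theta^{-1}$. By the uniformization theorem \cite[Theorem 0.1]{BM}, the closure of its image is the image of a real-analytic map $f:N\to M$, with $N$ a compact manifold of real dimension $2m$. The real Jacobian of $\pi\circ f$ is at most $CJ\circ f$, so the area formula gives
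$$\int_{S^\circ}e^{\ve L}\Theta\,\chi^m\le C\int_{f^{-1}(M^\circ)}e^{\ve L\circ f}.$$
On each component of $N$ meeting $f^{-1}(M^\circ)$, the function $e^{L\circ f}$ is bounded by a negative power of a nonzero real-analytic function. So the integral is finite for small $\ve$.
\end{proof}

For densities in $L^p$, $p>1$, the following equations have $\chi$-plurisubharmonic solutions \cite{EGZ1}, and these are H\"older continuous \cite{Ko}:
$$\om_S^m:=(\chi+\ddb\psi)^m=e^{\psi+G}\chi^m,\qquad(\chi+\ddb\psi_1)^m=c\,e^{\ve_0L}\Theta\chi^m.$$
Here $c$ is fixed by the total mass. Let $\alpha\in(0,1)$ be a H\"older exponent for $\psi$. If $m=1$, then $\psi$ is smooth on $S^\circ$ by linear elliptic regularity. Since $\binom nmVe^G\chi^m=\pi_*\Omega$, equation \eqref{tke} then holds with $\om_{\mathrm{WP}}=\chi-\ddb\log\pi_*\Omega$.

We use these equations in the viscosity sense \cite{EGZ2}. Let $U$ be continuous and plurisubharmonic, and let $F$ be a continuous positive volume form. If $(\ddb U)^m\ge F$ and a smooth $q$ touches $U$ from above, then $\ddb q>0$ and $(\ddb q)^m\ge F$ at that point. If $(\ddb U)^m=F$ and $q$ touches from below with $\ddb q>0$, then $(\ddb q)^m\le F$ there.

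\section{Estimates on the fibers}\label{secfib}

We first show that a quasi-plurisubharmonic function on a degenerating fiber is concentrated near boundedly many values.

\begin{lemma}\label{conc}
Let $y\in S^\circ$ and let $u\in C^\infty(M_y)$ satisfy $\om_0+\ddb u\ge0$. There is a set $\mathcal A\subset\mathbb R$ with at most $C$ elements such that
$$\int_{\{\mathrm{dist}(u,\mathcal A)\ge R\}}|du|\,\om_0^k\le Ce^{-R/C}\qquad\text{for all }R\ge0.$$
\end{lemma}
\begin{proof}
Use the subfamily of Lemma \ref{cover}, and fix smooth $h_a$ on $\overline{U_a}$ with $\ddb h_a\ge\om_0$. Let $u_{a,1}\ge u_{a,2}\ge\cdots$ be the values of $u+h_a$ on the fibers of $p_a|_{M_y}$, counted with multiplicity. Each partial sum $u_{a,1}+\dots+u_{a,j}$ is plurisubharmonic on $B_3$: it is continuous, and off the branch locus it is locally a maximum of plurisubharmonic functions. Let $c_{a,j}$ be the mean of $u_{a,j}$ on $B_2$ and put $N=\int_{M_y}|du|\om_0^k$. By Cramer's rule and by property (b),
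\begin{equation}\label{N}
\sum_{a,j}\int_{B_3}|\nabla u_{a,j}|\le C(N+1),\qquad N\le C\sum_{a,j}\int_{B_1}|\nabla u_{a,j}|+C.
\end{equation}
Recall that an $L^1$-bounded family of plurisubharmonic functions is precompact in $W^{1,p}_{\mathrm{loc}}$ for some $p>1$ \cite[Section 3.2]{Ho}, and is locally uniformly exponentially integrable \cite{Ze}.

We claim that $N\le C$. If not, take a sequence of fibers and functions with $N\to\infty$, along which the subfamily and the degrees are fixed. By \eqref{N} we may assume that $(u_{a,j}-c_{a,j})/N\to v_{a,j}$ in $W^{1,1}_{\mathrm{loc}}(B_3)$, and that some $v_{a,j}$ is nonconstant. The constant limits are zero. For each $a$ having a nonconstant limit, let $j(a)$ be the least index of one. Then $v_a:=v_{a,j(a)}$ is plurisubharmonic. Put
$$s_a=c_{a,j(a)}/N+\sup_{B_1}v_a.$$
After passing to a subsequence, a fixed index $a$ maximizes $s_a$.

By (b), outside a subset of $M_y$ of volume $o(1)$, the function $u/N$ is either at most $s_a+o(1)$ or within $o(1)$ of one of the numbers $c_{b,j}/N$. The image of the exceptional subset under $p_a$ has measure $o(1)$. We may assume that each $c_{b,j}/N-s_a$ converges in $[-\infty,\infty]$. It follows that $(v_a-\sup_{B_1}v_a)_+$ takes finitely many values almost everywhere on $B_3$. This function is in $W^{1,1}_{\mathrm{loc}}$, so it is constant, and hence zero. The maximum principle now makes $v_a$ constant, a contradiction.

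So the partial sums of the $u_{a,j}-c_{a,j}$ are bounded in $L^1(B_3)$. Therefore
$$\int_{B_1}\big(|\nabla u_{a,j}|^p+e^{|u_{a,j}-c_{a,j}|/C}\big)\le C.$$
The lemma follows from (b) and H\"older's inequality, with $\mathcal A=\{c_{a,j}\}$.
\end{proof}

\begin{proposition}\label{fib}
On $M_y$ we have $\osc\rho_y\le CL$ and $|d\rho_y|_{\om_0}\le e^{CL}$.
\end{proposition}
\begin{proof}
Write $\rho=\rho_y$ and $H=\osc\rho$. The set $\{\rho\ge\sup\rho-1\}$ has volume at least $e^{-CL}$, by the sub-mean value inequality in a small product chart.

The same holds for $\{\rho\le\inf\rho+1\}$, by B{\l}ocki's argument \cite{B1}. Indeed, take a product chart of radius $r=e^{-CL}$ centered at a minimum point. Let $P$ be the set where $\rho+c|w|^2$ has a supporting affine function of slope less than $cr/2$. On $P$ we have $\rho\le\inf\rho+1$ and
$$\det D^2(\rho+c|w|^2)\le C\det(\rho_{i\bar j}+c\delta_{ij})^2\le e^{CL}.$$
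The gradient image of $P$ contains a ball of radius $cr/2$, so $|P|\ge e^{-CL}$.

If $H$ is large, there is a unit interval $I\subset[\inf\rho+1,\sup\rho-1]$ at distance at least $H/C$ from the set $\mathcal A$ of Lemma \ref{conc}. Apply \eqref{poin} to the truncation of $\rho$ to $I$. This gives $e^{-CL}\le Ce^{-H/C}$, so $H\le CL$.

For the gradient we adapt \cite{B2}. Cover $M$ by finitely many balls $W_b'\Subset W_b$. Near each $\overline{W_b}$ choose finitely many holomorphic vector fields generating the coherent sheaf $\ker d\pi$. They span $\cV$ on $M^\circ$, with moderate loss. On overlaps, the generators for one ball are bounded combinations of those for another. Let $\vartheta_b$ be smooth with values in $[0,1]$, equal to $0$ on $W_b'$ and to $1$ near $\de W_b$. Put $s=\rho-\inf\rho+1$ and maximize
$$Q=\log|\xi\rho|^2-K\vartheta_b-As-\log s$$
over all $b$, all the chosen generators $\xi$ on $W_b$, and $M_y\cap\overline{W_b}$. For a large uniform $K$ the maximum is attained inside $W_b$.

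Let primes refer to $\of$. Put $h=\xi\rho$, $\cT=\tr'\om_0$ and $A_1=A+1/s$. We claim that $|h|\le e^{CL}$ at the maximum point, and may assume that $|h|\ge(A+1)s$. Differentiating the equation for $\rho$ along $\xi$ gives
$$\Delta'h=-\tr'(\mathcal L_\xi\om_0)+\mathcal L_\xi\Omega/\Omega=O(1+\cT).$$
Moreover $h_{\bar j}=\xi^l(g'_{l\bar j}-(g_0)_{l\bar j})$, so $g'^{i\bar j}\rho_ih_{\bar j}=h+O(|\de\rho|'\sqrt\cT)$. The condition $\de Q=0$ reads $h_i/h+\overline{h_{\bar i}/h}=A_1\rho_i+K\de_i\vartheta_b$. Hence
\begin{align*}
\Delta'\log|h|^2&=2\,\mathrm{Re}\Big(\frac{\Delta'h}{h}-\frac{g'^{i\bar j}(A_1\rho_i+K\de_i\vartheta_b)h_{\bar j}}{h}\Big)+2\frac{|\overline\de h|'^2}{|h|^2}\\
&\ge-C(1+\cT)-2A_1-\frac{|\de\rho|'^2}{2s^2},
\end{align*}
with $C$ independent of $A$. As $\Delta'\rho=k-\cT$, we obtain
$$0\ge\Delta'Q\ge(A-C)\cT+\frac{|\de\rho|'^2}{2s^2}-CA.$$
Fix $A=C+1$. Then $\cT\le C$ and $|\de\rho|'\le CL$. Since $\of^k/\om_0^k$ is moderate, so are $\tr_{\om_0}\of$ and $|h|$. This proves the claim, and $Q\le CL$ everywhere. Finally $s\le CL$, so every $|\xi\rho|$ is moderate.
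\end{proof}

We have no moderate bound for the derivatives of $\rho$ in the base directions. The following substitutes, built by Richberg-type gluing, use only one fiber.

\begin{lemma}\label{corr}
There is $C_0$ with the following property. Let $y_0\in S^\circ$ have coordinate $z_0$, and let $L=L(y_0)$, $0<\ve<1/2$ and $d=\ve e^{-C_0L}$. On $\{|z-z_0|\le d\}\subset M$ there are continuous functions $0\le\rho^\pm\le CL$ such that, at each point, $\rho^+$ is touched from below and $\rho^-$ from above by smooth functions $q^\pm$ with
\begin{align*}
\om_0+(1-\ve)\ddb q^+&\ge(1-\ve)\sigma^+-\ve^{-1}e^{C_0L}\chi,\\
(1-\ve)\om_0+\ddb q^-&\le\sigma^-+\ve^{-1}e^{C_0L}\chi.
\end{align*}
Here $\sigma^\pm\ge0$ have rank $k$, and $\binom nme^G(\sigma^\pm)^k\wedge\chi^m=e^{O(\ve)}\Omega$ at that point.
\end{lemma}
\begin{proof}
Take finitely many product charts $(z,w^j)$ with $|w^j|<3r$, $r=e^{-CL}$, such that the sets $\{|w^j|<r\}$ cover the region. Let $R_j(z,w^j)=(z_0,w^j)$, and add a constant so that $\inf\rho_{y_0}=1$. By Proposition \ref{fib}, on overlaps the functions $\rho_{y_0}\circ R_j$ differ by less than some $\delta=e^{CL}d$. Let $\vartheta$ be a cutoff with values in $[0,1]$, equal to $0$ on $B_1$ and to $1$ outside $B_2$. Put
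$$q_j^\pm=\rho_{y_0}\circ R_j\mp\delta\vartheta(w^j/r),\qquad\rho^+=\max_jq_j^+,\qquad\rho^-=\min_jq_j^-.$$
The extrema are attained with $|w^j|<2r$, so $\rho^\pm$ are continuous.

For an extremal $j$ take $q^\pm=q_j^\pm$ and $\sigma^\pm=R_j^*\om_{\mathrm{flat},y_0}$. The form
$$\om_0+\ddb q^\pm-\sigma^\pm=\om_0-R_j^*\om_0\mp\delta\ddb\vartheta(w^j/r)$$
is moderate, and its restriction to $\cV$ is $O(e^{CL}d)$. By Cauchy-Schwarz it lies between $\pm(\ve\om_0+\ve^{-1}e^{C_0L}\chi)$ if $C_0$ is large. This gives the two inequalities.

The volume identity clearly holds with $G(y_0)$ in place of $G$. On a fiber $M_y$ in the region, we have $\of\ge(1-\ve)\sigma^+$ at a maximum of $(1-\ve)\rho^+-\rho_y$, and $(1-\ve)\of\le\sigma^-$ at a maximum of $(1-\ve)\rho_y-\rho^-$. Taking top powers gives $|G(y)-G(y_0)|\le C\ve$.
\end{proof}

\section{Exponential decay estimates for the potential}\label{secpot}

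\begin{theorem}\label{pot}
There is $\gamma>0$ such that $|\vp-\psi|+|\dot\vp|\le Ce^{-\gamma t}$ on $M\times[0,\infty)$.
\end{theorem}
\begin{proof}
By \eqref{dot} it is enough to estimate $\vp-\psi$. We use the perturbed test function method of Evans \cite{Ev}. Let $\eta=e^{-\gamma t}$ and work on $t\ge T$. We choose first $\gamma$ small, then $T$ large, then $K$ large. The constants $C$ below depend on none of these.

\emph{Lower bound.} For $0<\delta\le1$ put $\underline\psi=(1-4\eta)\psi+\eta(\psi_1-\delta L-K)$. On $S^\circ$,
\begin{gather}
(1-\tau-\eta)\chi+\ddb\underline\psi\ge(1-4\eta)\om_S+\eta(\chi+\ddb\psi_1),\label{sub1}\\
\de_t\underline\psi+\underline\psi\le\psi-K\eta/4.\label{sub2}
\end{gather}
For large $K$, the function $W=\underline\psi-\vp$ is negative on $[T,T+1]$. Suppose that it first vanishes at $(x_0,t_0)$. Then $y_0=\pi(x_0)$ lies in $S^\circ$.

Restricting to the fiber gives $\om|_\cV\ge\tau\om_0|_\cV$ at this point. Restricting to a section tangent to the $\om$-orthogonal complement $\cH$, and using \eqref{sub1}, gives $(\om|_\cH)^m\ge c\eta^me^{\ve_0L}\Theta\chi^m$. By the equality case of \eqref{fischer}, $\om^n\ge c\eta^me^{\ve_0L}\tau^k\Omega$. On the other hand $\dot\vp+\vp\le\psi$ by \eqref{sub2}. Hence
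\begin{equation}\label{outer}
L(y_0)\le C(1+\gamma t_0).
\end{equation}

Apply Lemma \ref{corr} at $y_0$ with $\ve=\eta(t_0)$, and put $\lambda=c\ve$, with $c$ so small that $\lambda\ddb|z|^2\le\ve\chi/2$. By \eqref{outer}, for $\gamma$ small and $T$ large, we have for $t\in[t_0-d,t_0]$
\begin{equation}\label{small}
\tau L(y_0)\ll\lambda d^2,\qquad\tau\ve^{-1}e^{C_0L(y_0)}\le\eta/2.
\end{equation}
Maximize
$$W+(1-\ve)\tau\rho^+-\lambda\big(|z-z_0|^2+(t-t_0)^2\big)$$
over $|z-z_0|\le d$ and $t_0-d\le t\le t_0$. By \eqref{small}, at the maximum point $|z-z_0|<d$, $t>t_0-d$ and $\de_tW+W\ge-C\eta$. So \eqref{sub2} gives
$$\dot\vp+\vp\le\psi-K\eta/4+C\eta.$$

We may replace $\rho^+$ by $q^+$. Restricting to the fiber gives $\om|_\cV\ge(1-\ve)\tau\sigma^+|_\cV$. On a section tangent to the $\om$-orthogonal complement $\cH$, the function $q=\vp-(1-\ve)\tau q^++\lambda|z-z_0|^2$ touches $\underline\psi$ from above, up to a constant. Lemma \ref{corr} and \eqref{small} give $\om\ge(1-\tau-\eta)\chi+\ddb q$. So \eqref{sub1} implies $(\om|_\cH)^m\ge(1-4\eta)^me^{\psi+G}\chi^m$. Multiplying the two estimates, we obtain $\dot\vp+\vp\ge\psi-C\eta$. This is a contradiction for large $K$. Letting $\delta\to0$ proves the lower bound on all of $M$.

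\emph{Upper bound.} Now put $W=(1-4\eta)\vp-\psi-\eta(L+K)$, which is negative on $[T,T+1]$ for large $K$. Suppose that it first vanishes at $(x_0,t_0)$. On a coordinate ball of $M$ of radius $r$ centered at any point $x$, we have
\begin{equation}\label{mean}
(\vp-\psi)(x)\le\operatorname*{mean}_{B_r}(\vp-\psi)+Cr^\alpha,\qquad\operatorname*{mean}_{B_r}L\le C(1+|\log r|).
\end{equation}
The first inequality uses $\ddb\vp\ge-C\om_0$ and the H\"older continuity of $\psi$. The second is Jensen's inequality. Take $x=x_0$ and $r=\eta^{1/\alpha}$. Since $W(x_0)\ge\operatorname{mean}W$, we obtain \eqref{outer} again.

With $\ve,\lambda,d$ as before, maximize $W-\tau\rho^--\lambda(|z-z_0|^2+(t-t_0)^2)$. At the maximum point $\de_tW+W\ge-C\eta$. Since $\vp$ is bounded on both sides by now, this gives
$$(1-4\eta)(\dot\vp+\vp)\ge\psi+K\eta/2-C\eta.$$
Restricting to the fiber gives $(1-4\eta)\om|_\cV\le\tau\sigma^-|_\cV$. On a section tangent to $\cH=\ker\sigma^-$, the function $q=(1-4\eta)\vp-\eta L-\tau q^--\lambda|z-z_0|^2$ touches $\psi$ from below, up to a constant. By Lemma \ref{corr} and \eqref{small}, $\chi+\ddb q\ge(1-4\eta)\om>0$ on $\cH$. Hence $(1-4\eta)^m(\om|_\cH)^m\le e^{\psi+G}\chi^m$. Now \eqref{fischer} gives $\dot\vp+\vp\le\psi+C\eta$, a contradiction for large $K$.

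Thus $\vp\le\psi+C'\eta L$ on $M^\circ$. Applying \eqref{mean} with $r=\eta^{1/\alpha}$ gives $\vp\le\psi+C'(1+t)\eta$ on $M$. Decreasing $\gamma$ finishes the proof.
\end{proof}

\section{Estimates for the distance function}\label{secdist}

\begin{lemma}\label{crude}
We have $\om(t)\le\exp(Ce^t)\,\om_0$.
\end{lemma}
\begin{proof}
Put $U=e^t\tr_{\om_0}\om$ and $\cT=\tr_\om\om_0$. Applying \cite[Proposition 3.1]{TW2} to the unnormalized flow $e^t\om(t)$ gives, where $U\ge1$,
$$(\de_t-\Delta)\log U\le CU^{-2}\sqrt\cT\,|\de U|_\om+C\cT.$$
By Theorem \ref{pot}, for suitable $C_1$ the function $f=e^t(\vp+C_1)$ satisfies $1\le f\le Ce^t$ and $(\de_t-\Delta)f\ge\cT-Ce^t$. Following the idea of Phong-Sturm \cite{PS}, consider a maximum of $Q=\log U-Af-\log f$ on $M\times[0,t]$, attained at a positive time. There $|\de U|\le(A+1)U|\de f|$. If $U\ge(A+1)f$, the first term on the right above is at most $|\de f|^2/f^2+C\cT$. Then
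$$0\le(\de_t-\Delta)Q\le(C-A)\cT+C(A+1)e^t.$$
For large $A$ we get $\cT\le Ce^t$, and so $U\le Ce^{Ct}$ by \eqref{ma}. In all cases $Q\le C(1+t)$, which gives $\log U\le Ce^t$.
\end{proof}

The next lemma allows us to use such a weak bound. It is a variant of estimates of Li \cite{Li} and Guedj-Guenancia-Zeriahi \cite{GGZ}.

\begin{lemma}\label{length}
Let $\om$ be a smooth semipositive $(1,1)$-form and $\Phi$ a smooth function on $B_1\subset\mathbb C^j$. Suppose that $\om\le\ddb\Phi$, that $\om\le e^\Lambda\om_{\mathrm{Euc}}$ with $\Lambda\ge2$, and that $|\Phi(x)-\Phi(x')|\le A|x-x'|^\alpha+\eta$. Then on $B_{1/2}$,
$$d_\om(x,x')\le C\big(\sqrt A\,|x-x'|^{\alpha/4}+\sqrt\eta\log\Lambda+e^{-\Lambda/2}\big).$$
\end{lemma}
\begin{proof}
We may assume that $r=|x-x'|$ is small. Let $\mu(s)$ be the mean of $\Phi$ on the sphere of radius $e^s$ about $x$. It is convex and increasing, and $\mu''(s)$ is $4e^{2s}$ times the mean of the complex Hessian of $\Phi$ in the radial direction. So the radial segments between radii $e^{-2R}$ and $e^{-R}$ have mean length at most
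$$C\int_{-2R}^{-R}\sqrt{\mu''}\le C\sqrt{R\mu'(-R)}\le C\sqrt{\mu(-R/2)-\mu(-R)}\le C\sqrt{Ae^{-\alpha R/2}+\eta}.$$
Sum this over $R=2^i|\log2r|\le\Lambda$, $i\ge0$. Inside radius $e^{-\Lambda}$ use $\om\le e^\Lambda\om_{\mathrm{Euc}}$. This bounds the mean of $d_\om(x,\cdot)$ on $B_{2r}(x)$ by the stated quantity. The same holds for $x'$, and we average the triangle inequality over $B_r(x)$.
\end{proof}

\begin{proposition}\label{dist}
There is $\gamma>0$ such that $d_t\le C(d_0^\gamma+e^{-\gamma t})$. Every fiber $M_y$ has $d_t$-diameter at most $C_ye^{-\gamma t}$, and $C_y\le e^{CL(y)}$ for $y\in S^\circ$.
\end{proposition}
\begin{proof}
In a coordinate ball of $M$ choose a smooth $h$ with $\ddb h\ge\chi+\om_0$. Apply Lemma \ref{length} to $\Phi=\vp+h$, with $A=C$, $\eta=Ce^{-\gamma t}$ and $\Lambda=Ce^t$. Its hypotheses hold by Theorem \ref{pot} and Lemma \ref{crude}. After decreasing $\gamma$ we get the first assertion.

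Next let $f$ be a holomorphic map with bounded derivative from $B_1$ into the intersection of a fiber with such a ball. Then $\chi$ pulls back to zero and $\psi$ to a constant. So the lemma applies to $\Phi=(\vp+\tau h)\circ f$ with $A=0$, and $f(B_{1/2})$ has exponentially small diameter. By resolution of singularities, every fiber is covered by finitely many sets $f(B_{1/2})$. For regular fibers a moderate number suffices. Since the fibers are connected, the proposition follows.
\end{proof}

\section{Improvement of flatness}\label{secflat}

We first work locally. Consider a proper holomorphic submersion with connected fibers of dimension $k\ge0$ over a ball in $\mathbb C^m$, with coordinate $z$. Let $\om_B$ be a K\"ahler metric on the ball, and $\om_F$ a smooth real $(1,1)$-form which is positive on the fibers. Put $\om_\tau=\om_B+\tau\om_F$. Let $\cB_r$ be the preimage of a ball $B_r$ whose center lies in a fixed compact set. Given a Hermitian metric $\tom$, write
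$$\cM(v)=\log\frac{(\tom+\ddb v)^n}{\tom^n},$$
where $\tom+\ddb v>0$ is always understood. If $k=0$, then $\om_\tau=\om_B$ and the restrictions involving $\tau$ below are to be omitted.

\begin{proposition}\label{flat}
Given $\Lambda\ge1$ and $\nu>0$, there are $\sigma,C>0$ with the following property. Let $\sqrt\tau\le r_1\le r_0\le\sigma$. Suppose that on $\cB_{r_0}$ we have $\Lambda^{-1}\om_\tau\le\tom\le\Lambda\om_\tau$, and that there is a smooth function $h$ with
\begin{equation}\label{h}
|h|\le\sigma r_1^2,\quad-\sigma\om_\tau\le\ddb h\le\Lambda\om_\tau,\quad|\tom-\om_\tau|_{\om_\tau}\le\sigma+\Delta_{\om_\tau}h.
\end{equation}
If $|v|\le\delta r_0^2$ and $|\cM(v)|\le\sigma\delta$ on $\cB_{r_0}$, and $\delta(r_0/r_1)^\nu\le\sigma$, then there is a real affine function $\ell(z)$ such that
$$|v-\ell|\le C\delta(r_0/r_1)^\nu r_1^2\quad\text{on }\cB_{r_1}.$$
\end{proposition}

The function $h$ allows $\tom$ to differ from $\om_\tau$ on a thin set. This is needed only in Section \ref{secex}. We begin with a decay of oscillation.

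\begin{lemma}\label{oscl}
There is $\beta=\beta(\Lambda)\in(0,1/64)$ with the following property. Let $\sqrt\tau/\beta\le r\le\beta$ and $\delta\le\beta$. Suppose that $\Lambda^{-1}\om_\tau\le\tom\le\Lambda\om_\tau$, $0\le v\le\delta r^2$ and $|\cM(v)|\le\beta\delta$ on $\overline{\cB_r}$. Then $\osc_{\cB_{r/16}}v\le(1-\beta)\delta r^2$.
\end{lemma}
\begin{proof}
The constants $c,C$ will not depend on $\beta$. We may assume that $v\le\delta r^2/64$ somewhere in $\cB_{r/16}$. Use boundedly many charts $(z,w)$ with $|w|\le4$, such that the sets $\{|w|\le1\}$ cover $\overline{\cB_r}$. For one of them there is a set of points $a\in B_{r/16}$, of measure at least $cr^{2m}$, for which $v+\delta|z-a|^2$ attains its minimum in $\{|w|\le1\}$. For such $a$, and $|b|\le1$, the minimum over the chart of
$$v+\delta|z-a|^2+\delta\tau|w-b|^2$$
is at most $\delta r^2/16$. It is attained at a point of $\cB_{r/2}$ with $|w|<4$. Let $P$ be the set of these points.

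In the variables $(z,\sqrt\tau w)$ we have $D^2v\ge-2\delta$ on $P$. Together with $\cM(v)\le\beta\delta$, this gives $|D^2v|\le C\delta$ on $P$. The map sending a contact point to $(a,b)$ has Jacobian $\det(I+D^2v/2\delta)\le C$. Hence $|P|\ge cr^{2m}$, measured in the variables $(z,w)$.

The function $f=1-v/(\delta r^2)$ is nonnegative, and $f\ge1/2$ on $P$. Since $\cM(v)\le\Delta_{\tom}v$, we have $\Delta_{\tom}f\le\beta/r^2$. By Fubini's theorem there is a set $P'\subset B_{3r/4}$, with $|P'|\ge cr^{2m}$, such that $P$ fills a definite fraction of the preimage of $B_{\sqrt\tau}(a)$ for each $a\in P'$.

The operator $\tau\Delta_{\tom}$ is uniformly elliptic in the variables $(z/\sqrt\tau,w)$. The Krylov-Safonov weak Harnack inequality \cite[Theorem 4.8]{CC}, along a bounded chain of balls, shows that the fiberwise minimum $\underline f(z)$ of $f$ is at least $c-C\beta$ on $P'$. If $q(z)$ touches $\underline f$ from below, then $\Delta_{\tom}q\le\beta/r^2$ at some point of the fiber. So $\underline f$ is a viscosity supersolution of a uniformly elliptic Pucci equation on $B_r$, with right hand side $C\beta/r^2$. A second application of the weak Harnack inequality gives $\underline f\ge c-C\beta\ge\beta$ on $B_{r/16}$, for small $\beta$.
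\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
We claim that, for suitable $\theta\in(0,1/4)$ and $\sigma$, the following holds when $\max(r_1,\sqrt\tau/\sigma)\le r\le r_0$ and $\delta\le\sigma$. If $|v|\le\delta r^2$ and $|\cM(v)|\le\sigma\delta$ on $\cB_r$, then $|v-\ell|\le\theta^{-\nu}\delta(\theta r)^2$ on $\cB_{\theta r}$ for some affine $\ell$. The proposition follows by iterating the claim, since $\cM(v-\ell)=\cM(v)$. The last few scales cost only a constant.

Suppose that the claim fails along a sequence with $\sigma\to0$. Rescale $B_r$ to $B_1$. Lemma \ref{oscl} can be iterated any fixed number of times, far enough along the sequence. So a subsequence of $v/(\delta r^2)$ converges uniformly over $B_{1/2}$ to a continuous function $v_\infty(z)$ with $|v_\infty|\le1$. The rescaled metrics $\om_B$ converge to a constant metric.

Let a smooth function touch $v_\infty$ strictly from above. Write $q$ for $r^2$ times this function in the original variables, so that $\ddb q$ is bounded. For fixed $A$, the function $v-\delta(q-Ah)$ has a nearby local maximum. There $-\sigma\le\Delta_{\tom}q-A\Delta_{\tom}h$. By \eqref{h},
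$$|\Delta_{\tom}q-\Delta_{\om_\tau}q|\le C_q(\sigma+\Delta_{\om_\tau}h),\qquad\Delta_{\tom}h\ge\Lambda^{-1}\Delta_{\om_\tau}h-C\sigma.$$
Taking $A=\Lambda C_q$ gives $\Delta_{\om_B}q\ge-o(1)$. For touching from below use $q+Ah$, together with $\cM(\delta(q+Ah))=\delta\Delta_{\tom}(q+Ah)+O(\delta^2)$.

Thus $v_\infty$ is harmonic for a constant metric. So $|v_\infty-\ell|\le C_1\theta^2$ on $B_\theta$, with $C_1$ independent of $\theta$. Choosing $\theta$ in advance with $C_1+1\le\theta^{-\nu}$ gives a contradiction.
\end{proof}

We return to the flow.

\begin{theorem}\label{local}
Suppose that $\psi$ is smooth on $S^\circ$. Then the conclusion of Theorem \ref{main}(iii) holds, and $\om(t)\ge(1-o(1))\om_S$ on compact subsets of $M^\circ$.
\end{theorem}
\begin{proof}
Work over a small ball in $S^\circ$, for large $t$. Put $u=\vp-\psi-\tau\rho$ and $\tom=\om_S+\tau(\om_0+\ddb\rho-\chi)$. Then $\om=\tom+\ddb u$ and
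$$\dot u+u=\cM(u)+\mathcal E,\qquad\mathcal E=\log\frac{\tom^n}{\tau^ke^\psi\Omega}.$$
Here $\mathcal E$ is $O(\tau)$ together with all its derivatives. Theorem \ref{pot} gives $|u|+|\dot u|\le C\tau^\gamma$. At a fixed time $t_0$, write $\tau=e^{-t_0}$ and apply Proposition \ref{flat} with $\om_\tau=\tom$, $h=0$, $r_0=\tau^{\gamma/8}$, $r_1=\sqrt\tau$, $\delta=\tau^{\gamma/2}$ and $\nu=\gamma/2$. We get $|u-\ell|\le C\tau^{1+\gamma/4}$ on $\cB_{\sqrt\tau}$.

In the variables $((z-z_0)/\sqrt\tau,w)$ and $s=(t-t_0)/\tau$, put $U=\tau^{-1}(u-e^{t_0-t}\ell)$. On a parabolic cylinder of fixed size, $|U|\le C\tau^{\gamma/4}$ and
\begin{equation}\label{resc}
\de_sU+\tau U=\mathcal F(D^2U,\cdot)+\mathcal E.
\end{equation}
Here $\mathcal F$ is the operator $\cM$ for the uniformly smooth metrics $\tau^{-1}\tom$. We replace $\mathcal F$ by $\max(\mathcal F,-1)$ and extend it by $-1$ outside the positive cone. This does not change the equation for $U$.

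We use Wang's parabolic version \cite[Theorem 1.1]{Wa} of Savin's theorem. It concerns degenerate elliptic operators that are smooth and uniformly elliptic near the zero function, which is assumed to be a solution. It says that solutions with small enough supremum norm have small $C^2$ norm and bounded $C^{2,\alpha}$ norm in the interior. To make zero a solution, add a real variable $x_0$ and put $W=U+\sqrt\tau(x_0^2/2+s)$. Then $\de_sW+\tau W=\mathcal F+a\,\de_{x_0}^2W$, for a coefficient $a=1+O(\sqrt\tau)$ with bounded derivatives. So the theorem applies to $W$.

Schauder estimates for \eqref{resc} now give $\|U\|_{C^j}\le C_j\tau^{\gamma/4}$ for all $j$. Therefore $|\om-\tom|_{\tom}$ and $\|e^t\ddb u|_{M_y}\|_{C^j}$ are $O(\tau^{\gamma/4})$. Since $\tom\ge(1-C\tau)\om_S$, the theorem follows.
\end{proof}

\section{An example in which curves of the base are pinched}\label{secex}

Let $\zeta=e^{2\pi\sqrt{-1}/3}$, let $E=\mathbb C/\mathbb Z[\zeta]$ with coordinate $w$, and let $\Sigma$ be the genus four curve $z^3=x^6-1$. Let $\mathbb Z_3$ act on $\Sigma\times E$ by $(z,w)\mapsto(\zeta z,\zeta^{-1}w)$. The quotient has $A_2$ singularities, and we let $X$ be its minimal resolution, which is crepant. Then $X\to\Sigma/\mathbb Z_3=\mathbb P^1$ is an elliptic surface with $K_X$ the pullback of $\mathcal O(2)$. Its singular fibers lie over the six branch points $p_i$. Over each $p_i$, the resolution of the point $z=w=0$ has a chart with coordinates $(z^3,\,w/z^2)$.

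Let $Y$ be a curve of genus at least two with a nonzero holomorphic $1$-form $\theta$. Put $M=Y\times X$. Then $S=Y\times\mathbb P^1$ and $D=\bigcup_iY\times\{p_i\}$. We take $L$ to be a function on $\mathbb P^1$.

Let $\om_Y,\om_\Sigma$ be the metrics with $\Ric=-\om$, and let $\om_E=\sqrt{-1}dw\wedge d\bar w$. There is a K\"ahler metric $\om_X$ on $X$ equal to $\om_\Sigma+\om_E+\ddb\varrho$ off the exceptional curves, where $\varrho$ is smooth there and has logarithmic poles along them. To get it, modify the orbifold metric by a continuous potential into a K\"ahler metric on the quotient variety, and then subtract a small exceptional divisor. We have $-CL\le\varrho\le C$.

Choose a complex-valued $a_0\in C_c^\infty(\mathbb C)$ with
$$a_0(\xi)=(\sqrt{-1})^{j}\log|\xi|^2\quad\text{on }A_j=\{2j+1\le|\xi|\le2j+2\},\quad j=0,1.$$
Let $a\in C^\infty(X)$ be supported in the six charts and equal to $a_0(w/z^2)$ for small $|z|$. For small $\ve>0$ put
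$$\mu=\ve\sqrt{-1}\big(\theta\wedge\overline{\de a}+\de a\wedge\overline\theta\big),\qquad\om_0=\om_Y+\om_X+\mu.$$
This is a Hermitian metric with $\de\overline\de\om_0=0$. Completing the square shows that
\begin{equation}\label{square}
\om_Y':=\om_Y+\tau\mu+\ve^2\tau^2|\theta|^2\sqrt{-1}\de a\wedge\overline{\de a}
\end{equation}
is semipositive of rank one. It restricts to $\om_Y$ on $TY$.

The product $\om_P=\om_Y+\om_\Sigma+\tau\om_E$ solves \eqref{flow} off the exceptional set. So there
$$\om=\om_P+\tau\mu+\ddb u,\qquad\dot u+u=\log\frac{\om^3}{\om_P^3},\qquad u(0)=\varrho.$$
Since the resolution is crepant, $u-\tau\varrho$ extends continuously to $M$.

\begin{lemma}\label{exrate}
For large $t$ we have $|u|\le Ce^{-9t/10}L$ on $M^\circ$. In particular $\om_S=\om_Y+\om_\Sigma$.
\end{lemma}
\begin{proof}
At a spatial maximum of $u$ we have $\om\le\om_P+\tau\mu$. Fischer's inequality for $TY\oplus TX$ gives $\om^3\le\om_P^3$ there. Hence $u\le C\tau$.

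Fix $A$ with $\ve^2|\theta|^2\sqrt{-1}\de a\wedge\overline{\de a}\le A\om_X$. Put $\eta=e^{-9t/10}$ and $\underline u=A\tau^2\varrho-\eta(L+K)$. For $t\ge T$, with $T$ large, $u-\underline u\to+\infty$ along $\pi^{-1}(D)$. For large $K$ it is positive at time $T$. At a first zero, \eqref{square} and $\ddb L\le C\om_\Sigma$ give
$$\om\ge\om_Y'+(1-C\eta)(\om_\Sigma+\tau\om_E).$$
So $\dot u+u\ge-C\eta$. But there $\dot u+u\le\dot{\underline u}+\underline u\le-K\eta/10$, which is impossible for large $K$.
\end{proof}

\begin{proposition}\label{pinch}
Suppose that $d_t\to\pi^*d_\infty$ uniformly along a sequence $t\to\infty$, with $d_\infty$ continuous. Then $d_\infty$ vanishes on each curve $Y\times\{p_i\}$.
\end{proposition}
\begin{proof}
Work on a small disc in $Y$ with a coordinate $y$ such that $\theta=dy$, and write $\om_Y=g_Y\sqrt{-1}dy\wedge d\bar y$. Fix $\lambda\in(0,1)$. Constants may depend on $\lambda$ unless we say otherwise. For a point $y_0$ of the disc and large $t$, put
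$$z_t=\lambda\tau^{1/4},\qquad\xi=w/z_t^2,\qquad b(\xi)=\ve\,\de_\xi a_0,\qquad g=g_Y(y_0).$$
Let $\cB$ be the product of $E$ with the ball of radius $r_0=\tau^{3/10}$ about $(y_0,z_t)$ in $Y\times\Sigma$. On $\cB$ we have $z/z_t=1+O(\tau^{1/20})$. Also $|\tau\,d\xi|_{\om_P}$ is comparable to $\lambda^{-2}$.

Solve on $E$ the equation
$$\ddb f=g^{-1}|b(\xi)|^2\sqrt{-1}d\xi\wedge d\bar\xi-c_1\om_E,$$
where $f$ has mean zero and the constant $c_1$ is bounded. Green's formula gives $|f|\le Ct$. Put $\tom=\om_P+\tau\mu+\tau^2\ddb f$ and $v=u-\tau^2f$, so that $\om=\tom+\ddb v$. On $\cB$, with the error measured by $\om_P$,
\begin{equation}\label{model}
\tom=g\sqrt{-1}\,e\wedge\bar e+\om_\Sigma+\tau\om_E+O(\tau^{1/20}),\qquad e=dy+\tau g^{-1}b(\xi)\,d\xi.
\end{equation}
So $\tom$ is uniformly equivalent to $\om_P$, and $\tom^3=(1+O(\tau^{1/20}))\om_P^3$. Lemma \ref{exrate} and \eqref{dot} give $|v|\le\tau^{4/5}$ and $|\cM(v)|\le C\tau^{1/20}$ on $\cB$.

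Define $f_1$ like $f$, with $|b|^2$ replaced by a nonnegative bump function equal to one on the support of $b$. For a large constant $A$, the function $h=A\tau^2f_1$ satisfies \eqref{h} with $\om_\tau=\om_P$, provided $r_1\ge\tau^{1-\nu}$ and $t$ is large. Take $\nu=1/200$.

We apply Proposition \ref{flat} twice. First take $\delta=\tau^{1/30}$, and pass from radius $r_0$ to radius $\sqrt\tau$. Then use the case $k=0$ in the coordinates $(y,z,\sqrt\tau w)$, centered at $(y_0,z_t,0)$, and pass from radius $c\sqrt\tau$ to radius $\tau^{1-\nu}$. We obtain a function $\ell$, affine in these coordinates, with
\begin{equation}\label{fine}
|v-\ell|\le C\tau^{1/30-2\nu}\tau^{2-2\nu}=o(\tau^2)
\end{equation}
on the last ball. Since $\sqrt\tau w=\lambda^2\tau\xi$, this ball contains any given bounded region in the variables $((y-y_0)/\tau,\,(z-z_t)/\tau,\,\xi)$, once $t$ is large.

For $j=0,1$ fix a smooth probability density in these variables, compactly supported where $\xi\in A_j$ and invariant under rotations of $\xi$. Call the resulting measure $\mathfrak m$. Define a real vector field $Z$ by
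$$Zy=(\sqrt{-1})^{j+1},\qquad Zz=0,\qquad Z\xi=-\frac{\sqrt{-1}\,g\,\xi}{\ve\tau}.$$
On $A_j$ we have $b=\ve(\sqrt{-1})^j/\xi$, so $e(Z)=0$. By \eqref{model}, $|Z|^2_{\tom}\le C_2\lambda^4+o(1)$, where $C_2$ is \emph{independent of $\lambda$}. Both $\tau Z$ and $\mathfrak m$ are uniformly smooth in the rescaled variables. Integrating by parts twice and using \eqref{fine}, we get
$$\int|Z|_\om^2\,d\mathfrak m\le C_2\lambda^4+o(1),$$
uniformly in $y_0$.

Fix $x_*\in M$ and put $F_t(y_0)=\int d_t(x_*,\cdot)\,d\mathfrak m$. The rotational part of $Z$ preserves $\mathfrak m$. So the derivative of $F_t$ in the direction $(\sqrt{-1})^{j+1}$ equals $\int Z\,d_t(x_*,\cdot)\,d\mathfrak m$, which is at most $\sqrt{C_2}\lambda^2+o(1)$ in absolute value. For both values of $j$, the functions $F_t$ converge along our sequence to $F(y)=d_\infty(\pi(x_*),(y,p_i))$. Thus $F$ is $\sqrt{C_2}\lambda^2$-Lipschitz in both coordinate directions.

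As $\lambda$ is arbitrary, $F$ is locally constant away from the zeros of $\theta$. By continuity it is constant on $Y$. Taking $x_*$ over $Y\times\{p_i\}$ finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{secproofs}

\begin{proof}[Proof of Theorem \ref{diam}]
The estimate is in Proposition \ref{dist}. By the Arzel\`a-Ascoli argument, a subsequence of $d_{t_i}$ converges uniformly to a continuous pseudo-distance on $M$. It vanishes on each fiber, again by Proposition \ref{dist}. Hence it descends to a continuous pseudo-distance on $S$.
\end{proof}

The following lemma identifies the limit in both remaining theorems.

\begin{lemma}\label{ident}
Suppose that $\psi$ is smooth on $S^\circ$, and that the length distance $d_S$ of $(S^\circ,\om_S)$ extends continuously to $S\times S$. Let $\bar d$ be the largest pseudo-distance on $S$ which is at most $d_S$ and vanishes on each connected component of $D$. If every limit $d_\infty$ in Theorem \ref{diam} vanishes on these components, then $d_t\to\pi^*\bar d$ uniformly. The metric space defined by $\bar d$ is homeomorphic to $S$ with each component of $D$ pinched to a point.
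\end{lemma}
\begin{proof}
Lifting paths in $S^\circ$ and using Theorem \ref{local} gives $d_\infty\le d_S$. Hence $d_\infty\le\bar d$.

Conversely, fix $y\in S$ and $\delta>0$. The function $\bar d(y,\cdot)$ takes finitely many values on $D$. Compose it with a $1$-Lipschitz function on $\mathbb R$ which is constant near these values and within $\delta$ of the identity. The result $f$ is $1$-Lipschitz for $d_S$ and locally constant near $D$. By Theorem \ref{local}, $f\circ\pi$ is $(1+o(1))$-Lipschitz for $d_t$. Thus $d_\infty\ge\bar d-2\delta$. So every limit equals $\bar d$.

Finally, smooth functions that are locally constant near $D$ are $\bar d$-Lipschitz, and they separate the points of the pinched space. The natural map from the pinched space is therefore a continuous bijection, and so a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Here $\psi$ is smooth on $S^\circ$, so (iii) is Theorem \ref{local}. We have $\om_S=e^{\psi+G}\chi$ with density in $L^p$, $p>1$. The functions $d_S(y,\cdot)$ therefore have gradients bounded in $L^{2p}(S)$. By Morrey's inequality, $d_S$ extends to a H\"older continuous function on $S\times S$. Since $D$ is finite, Lemma \ref{ident} applies with $\bar d=d_S$. This proves (i) and the assertion about the completion.

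For (ii), fix a small $\gamma'>0$. Proposition \ref{dist} treats the finitely many singular fibers, and also the fibers with $L(y)\le\gamma't$. If $L(y)>\gamma't$, the {\L}ojasiewicz inequality puts all of $M_y$ within $d_0$-distance $Ce^{-c\gamma't}$ of one singular fiber. The first estimate of Proposition \ref{dist} then gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
For $(n,m)=(3,2)$ take the example of Section \ref{secex}, with $\ve$ as small as we like. The metric $\om_S=\om_Y+\om_\Sigma$ is an orbifold metric, so $d_S$ extends continuously. By Proposition \ref{pinch} and Lemma \ref{ident}, the flow converges to $Y\times\mathbb P^1$ with the six curves $Y\times\{p_i\}$ pinched to points. Each of these points has a neighborhood homeomorphic to the cone over $Y\times S^1$. Its second local homology group is $H_1(Y\times S^1)\ne0$, so the limit is not a topological manifold.

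In general, take the product of this example with $m-2$ hyperbolic curves and $n-m-1$ flat elliptic curves. The flow is a product, and its limit is the product of the space above with the hyperbolic curves. By the K\"unneth formula it has nonzero local homology in degree $2m-2$, so it is again not a manifold.
\end{proof}

\end{document}
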